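\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\def\R{\mathbb{R}}
\def\e{\epsilon}
\def\jr{\langle r\rangle}
\def\jt{\langle t\rangle}
\def\jh{\langle h\rangle}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cM{\mathcal{M}}
\def\cR{\mathcal{R}}
\def\cJ{\mathcal{J}}
\def\cG{\mathcal{G}}
\def\cT{\mathcal{T}}
\def\cE{\mathcal{E}}
\def\one{\mathbf{1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Hartree equation for positive ions]{The Hartree equation for positive ions: \\ asymptotic stability of the ground state}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
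We study the time-dependent Hartree equation of an atom with nuclear charge $Z$. We prove that the ground state of mass $N$ is asymptotically stable under radial perturbations in the energy space, for every ratio $N/Z\in(0,1)$ outside a closed countable set. The ground state need not be small, and no spectral hypothesis is made. In particular, the global attractor conjecture of Lenzmann and Lewin holds for radial data near these states.

There are two obstacles: the linearized operator has infinitely many internal modes, and the nonlinearity is long-range. We overcome them by an approximate commutation between the long-range part of the nonlinearity and cutoffs in energy, combined with local decay estimates. The spectral problem is solved by conjugating it to a fourth order differential equation, and all the Fermi golden rules are verified by analytic continuation from the hydrogen atom.
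\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
This paper concerns the long-time behavior, near the ground state, of the Hartree equation
\begin{equation}\label{Hartree}
i\partial_tu=-\Delta u-\frac{Z}{|x|}u+\Big(\frac1{|x|}*|u|^2\Big)u,\qquad u(0)=u_0\in H^1(\R^3).
\end{equation}
This is the mean-field model for an electron cloud around a nucleus of charge $Z>0$. We want to show that a slightly excited ion returns to a ground state by emitting radiation.

\subsubsection*{Assumptions}
We work under two conditions.
\begin{itemize}
\item The initial datum is radial and close in $H^1$ to the ground state $Q_N$ of mass $N$.
\item The ion is positively charged, that is, $0<N<Z$.
\end{itemize}
No spatial decay of the perturbation is required, and $N/Z$ may be arbitrarily close to $1$.

\subsection{Background and previous results}
Equation \eqref{Hartree} is globally well-posed in $H^1$ by Chadam-Glassey \cite{CG}. It conserves the mass $\|u\|_{L^2}^2$ and the energy
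\[
\int|\nabla u|^2-Z\int\frac{|u|^2}{|x|}+\frac12\iint\frac{|u(x)|^2|u(y)|^2}{|x-y|}.
\]
For $0<N\le Z$ the energy has a unique positive minimizer $Q_N$ of mass $N$, and it is radial \cite{LS,BBL}.

Lenzmann and Lewin \cite[Conjecture 1]{LL} conjectured that every weak $H^1$ limit of a solution along a sequence $t_n\to\infty$ is a stationary state. They proved that, in time average, the mass in a fixed ball is eventually at most $4Z$, and at most $2Z$ for radial solutions. For a repulsive nucleus there are no bound states, and Xie \cite{X} recently proved modified scattering for large weighted data. For $Z>0$ we are not aware of an asymptotic stability result for any ground state of \eqref{Hartree}.

The expected mechanism is the radiation damping of internal modes through a nonlinear Fermi golden rule. It goes back to Sigal \cite{Si}, Buslaev-Perelman \cite{BP}, Soffer-Weinstein \cite{SW} and Tsai-Yau \cite{TY}. Any finite number of modes is allowed in Cuccagna \cite{Cu} and Cuccagna-Maeda \cite{CM}. Virial arguments in the energy space were developed by Kowalczyk-Martel-Mu\~noz \cite{KMM} and Martel \cite{Ma}. See \cite{LPPSS,CLY} for recent results on vortices and kinks. Small solitary waves with a short-range Hartree interaction and no internal mode are treated by Gustafson-Nakanishi-Tsai \cite{GNT}.

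In all of these stability results the number of internal modes is finite. For \eqref{Hartree} the mean field has the attractive tail $-(Z-N)/|x|$, which produces infinitely many of them. They accumulate at the edge of the continuous spectrum and live on larger and larger scales. Through the Coulomb kernel they interact with the radiation at all distances.

\subsection{Ideas of the proof}
Our approach is related to an idea that Chen and Pusateri \cite{CP} used for small solutions of the one-dimensional cubic NLS with a potential. They split the nonlinearity into a singular part, responsible for the long-range effects, and a regular part, which is localized in space. The singular part commutes with the vectorfield $\partial_k$ up to a localized term. Both this commutator and the regular part are then controlled by improved local decay. Our argument has a similar structure, with a different operator in place of $\partial_k$.

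Let $\eta$ be the difference between the solution and a modulated ground state. The singular part of its equation is $U\eta$, where $U$ is the time-dependent Coulomb potential of the cloud. Because of the internal modes, local norms of $\eta$ can only be expected to lie in $L^4_t$. Let $F$ denote, roughly, the square of such a norm. The radiation should satisfy an improved bound, in $L^2_t$. We isolate it by setting
\[
\zeta=\chi(D)\eta,\qquad D=i\partial_t,\qquad \operatorname{supp}\chi\subset(0,\infty).
\]
The operator $\chi(D)$ commutes exactly with every time-independent operator, so it removes all the internal modes at once. The main nonlinear estimate is the approximate commutation
\begin{equation}\label{introcomm}
\big\|[\chi(D),U]\eta\big\|_{L^2(\R_t\times\{|x|\simeq R\})}\lesssim R^{-3/4}F .
\end{equation}
Any power better than $R^{-1/2}$ is admissible in a local smoothing estimate. A first order expansion of the commutator gives only $R^{-1/2}$, and we need a second order cancellation. We also need to control $\eta$ at distance $R$ by $F$. This comes from the attraction of the nucleus: a wave at distance $R$ is seen near the origin within the Kepler time $R^{3/2}$.

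It follows from \eqref{introcomm} that the regular part, tested against the generalized eigenfunctions, is much smaller than $F$ when $F$ is large. If $F$ were unbounded, a rescaling would therefore produce a nonzero solution of the linearized equation whose quadratic interactions do not radiate. We exclude it by looking at its lowest positive frequency. Using the edge of the time spectrum of a limiting trajectory is an idea of Komech-Komech \cite{KK}, and closing an $L^4_t$ bound on local norms is in the spirit of \cite{KMM,Ma}.

For the spectral theory we use a Darboux transformation, as Chang-Gustafson-Nakanishi-Tsai \cite{CGNT} did for NLS. Here it turns the nonlocal linearized system into a fourth order differential equation, to which a sign argument of Leighton-Nehari \cite{LN} applies. Positivity arguments for ODEs were used to exclude embedded eigenvalues for the cubic NLS by Li-Yang \cite{LY}.

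\subsection{Results}
\begin{thm}\label{main}
There is a countable set $\mathcal Z\subset(0,1)$, possibly empty and closed in $[0,1)$, with the following property. Let $Z>0$ and $N/Z\in(0,1)\setminus\mathcal Z$. There is $\e_0>0$ such that, if $u_0$ is radial and
\[
\e:=\|u_0-Q_N\|_{H^1}\le\e_0,
\]
then the solution of \eqref{Hartree} can be written as $u(t)=e^{-i\theta(t)}(Q_{a(t)}+\mathrm v(t))$, with $a,\theta\in C^1(\R)$ and
\begin{equation}\label{mainbounds}
\sup_t\big(|a(t)-N|+\|\mathrm v(t)\|_{H^1}\big)\lesssim\e,\qquad \int_\R\|\langle x\rangle^{-3}\mathrm v(t)\|_{L^2}^4\,dt\lesssim1 .
\end{equation}
Moreover $a(t)$ has a limit $N_+$ as $t\to+\infty$, and
\begin{equation}\label{mainconv}
e^{i\theta(t)}u(t)\longrightarrow Q_{N_+}
\end{equation}
weakly in $H^1(\R^3)$, and strongly in $L^2_{\rm loc}$ and in $L^p(\R^3)$ for $2<p<6$.
\end{thm}

We add some consequences and comments.
\begin{enumerate}
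\item {\bf The global attractor}. By \eqref{mainconv}, the conjecture of \cite{LL} holds on an open set of radial data which contains all these ground states. The same conclusions hold as $t\to-\infty$ by time reversal.
\item {\bf The exceptional set}. The set $\mathcal Z$ consists of the ratios at which one of the explicit coefficients \eqref{Gamma} vanishes. It avoids an interval $(0,\delta)$, and its complement is open, dense and of full measure. We do not know whether it is empty. All the other spectral properties are proved for every $0<N<Z$.
\item {\bf What is not covered}. We do not treat non-radial perturbations or the case $N\ge Z$, and we do not describe the asymptotics of the escaping part $\mathrm v$.
\end{enumerate}

\subsection{Organization}
Section \ref{secspec} contains the spectral theory. In Section \ref{secdec} we decompose the equation and prove the basic local decay estimate. The singular and the regular parts are treated in Sections \ref{secsing} and \ref{secreg}. In Section \ref{secconv} we show that $a(t)$ converges and conclude. Appendix \ref{app} verifies the Fermi golden rules at zero mass.

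\subsection*{Notation}
A prime denotes $\partial_r$ and a dot denotes $\partial_t$. We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and the scalar product of $L^2(0,\infty)$, the latter being linear in the first argument, and $\jr=(1+r^2)^{1/2}$. We set
\[
X_\alpha=e^{-\alpha r}L^2(0,\infty),\qquad X^1_\alpha=e^{-\alpha r}H^1_0,\qquad X_\alpha^2=e^{-\alpha r}(H^2\cap H^1_0),
\]
and use the same symbols for $\mathbb C^2$-valued functions. The time spectrum of a tempered function of $t$ is the support of its Fourier transform, with the convention that $e^{-iEt}$ has spectrum $\{E\}$. Sums over $R$ and $\Lambda$ are dyadic.

\section{Generalized eigenfunctions and spectral theory}\label{secspec}

\subsection{Basic properties of the ground state}
The scaling $\mu^2u(\mu^2t,\mu x)$ multiplies both $N$ and $Z$ by $\mu$, so from now on $Z=2$. By Newton's theorem, $f=\sqrt{4\pi}\,ru\in H^1_0(0,\infty)$ solves
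\begin{equation}\label{radial}
Df=Hf+\Phi[|f|^2]f,\qquad H=-\partial_r^2-\frac2r,\qquad \Phi[\rho](r)=\int_0^\infty\frac{\rho(s)\,ds}{\max(r,s)} .
\end{equation}
Note that $\Phi[\rho]'=-r^{-2}\int_0^r\rho$ and that $\mathcal D(\rho):=\int\Phi[\rho]\rho=\|\Phi[\rho]'\|^2$ for real $\rho$. The energy is $\cE(f)=\langle Hf,f\rangle+\frac12\mathcal D(|f|^2)$.

For $0<N<2$ write $q=q_N=\sqrt{4\pi}\,rQ_N=\sqrt N\varphi$, and set
\[
V=-\frac2r+N\Phi[\varphi^2],\qquad L=-\partial_r^2+V+\omega,\qquad Kg=N\varphi\,\Phi[\varphi g],
\]
where $\omega=\omega_N$ is such that $L\varphi=0$. Since $\varphi>0$ we have $L\ge0$. Since $V\le-(2-N)/r$ we have $\omega>0$, and we put $k=\sqrt\omega$. Also $K\geq0$. We include the value $N=0$ by setting $\varphi=2re^{-r}$ and $\omega=1$. We will use
\begin{gather}
V'>0,\qquad V''+2V'/r=-N\varphi^2/r^2,\label{Vid}\\
\cE(f)+\omega\|f\|^2=\langle Lf,f\rangle+\tfrac12\mathcal D(|f|^2-q^2)-\tfrac12\mathcal D(q^2).\label{Eid}
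\end{gather}

\begin{lem}\label{shape}
Let $0\le N<2$ and $\sigma=-\varphi'/\varphi$. Then
\[
\min(r,1)e^{-kr}\lesssim\varphi\lesssim re^{-kr},\qquad \sigma'\ge(k-\sigma)^2,
\]
and $(\sigma,\sigma',\sigma'')\to(k,0,0)$ as $r\to\infty$.
\end{lem}

\begin{proof}
The function $z=-rV$ is positive and nonincreasing. Let $g=re^{-kr}$. The Wronskian $\varphi'g-\varphi g'$ vanishes at $0$ and $\infty$, and its derivative is $(2k-z)\varphi g/r$. It is therefore nonpositive. So, with $h=e^{kr}\varphi$, the function $h/r$ is nonincreasing. From $h''-2kh'=-zh/r$ we get
\[
h'(r)=\int_0^\infty e^{-2ks}\,\frac{z(r+s)h(r+s)}{r+s}\,ds .
\]
Thus $h$ is increasing and concave, which gives the bounds on $\varphi$. Moreover $k-\sigma=h'/h\in(0,1/r]$ and $\sigma'=(h'/h)^2-h''/h$. The limits of $\sigma'$ and $\sigma''$ follow from $\sigma'=\sigma^2-V-\omega$.
\end{proof}

In particular $K:X_{-\alpha}\to X^1_\alpha$ is bounded for $0\le\alpha<k$, and $V,K:X^2_\alpha\to X_\alpha$ are compact for $|\alpha|<k$. For real $z$, the operator $-\partial_r^2+z:X^2_\alpha\to X_\alpha$ is invertible if $z>\alpha^2$. If $z<\alpha^2$, it is Fredholm of index $1$ for $\alpha<0$ and of index $-1$ for $\alpha>0$. This determines all the Fredholm indices below.

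For instance, let $|\alpha|<k$. Then $L+K+\lambda$ for $\lambda>0$, and $L+2K$ for $N>0$, are isomorphisms $X^2_\alpha\to X_\alpha$. Indeed they have index zero, they are injective for $\alpha\ge0$ by positivity, and the case $\alpha<0$ follows by duality. The conjugated operators are semibounded, so
\begin{equation}\label{ell}
\|(L+K+\lambda)^{-1}\|_{X_\alpha\to X_\alpha}\lesssim\lambda^{-1},\qquad\lambda\ge\omega .
\end{equation}

The map $N\mapsto(\varphi,\omega)$ is real analytic on $[0,2)$, locally with values in $X^2_\alpha\times\R$ for any $0\le\alpha<k$. To see this for $N>0$, solve $(H+\Phi[q^2]+\omega)q=0$ for $q$ in terms of $\omega$ by the analytic implicit function theorem. The linearization is $L+2K$, and $dN/d\omega=-2\langle(L+2K)^{-1}q,q\rangle<0$. At $N=0$, apply the same theorem to $L\varphi=0$, $\|\varphi\|=1$. Along these local branches $0$ remains the lowest eigenvalue of $L$, so they consist of minimizers by \eqref{Eid}. Differentiation gives, for $N>0$,
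\begin{equation}\label{dq}
(L+2K)\partial_Nq=-(\partial_N\omega)q,\qquad\partial_N\omega\neq0,\qquad\langle q,\partial_Nq\rangle=1/2 .
\end{equation}

\subsection{The linearized operator}
The linearized equation is $D\xi=L\xi+K(\xi+\bar\xi)$. Equivalently,
\[
D\begin{pmatrix}\xi\\ \bar\xi\end{pmatrix}=\cL\begin{pmatrix}\xi\\ \bar\xi\end{pmatrix},\qquad \cL=\begin{pmatrix}L+K&K\\-K&-L-K\end{pmatrix}.
\]
The transpose of $\cL$ is $\sigma_3\cL\sigma_3$, where $\sigma_3=\operatorname{diag}(1,-1)$. For $\Psi=(\psi^+,\psi^-)$ we write $p=\psi^++\psi^-$ and $m=\psi^+-\psi^-$. Then $\cL\Psi=\lambda\Psi$ reads
\begin{equation}\label{pm}
(L+2K)p=\lambda m,\qquad Lm=\lambda p .
\end{equation}
We have $L=A^*A$ with $A=\partial_r+\sigma=\varphi\,\partial_r\varphi^{-1}$, and we set $\widetilde L=AA^*=-\partial_r^2+\sigma^2+\sigma'$.

\begin{lem}\label{nofast}
Let $0\le N<2$, $\lambda>0$ and $\Re\sqrt{\omega-\lambda}<\alpha<k$. Then $\cL-\lambda$ is injective on $X^2_\alpha$.
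\end{lem}

\begin{proof}
Let $\Psi\in X^2_\alpha$ be a real solution and put $y=(m/\varphi)'$, so that $Am=\varphi y$. The second equation in \eqref{pm} gives $\varphi^2y=-\lambda\int_0^r\varphi p$. Hence $y=O(r)$ at the origin, and $\lambda AKp=N\varphi^3y/r^2$. Applying $\lambda A$ to the first equation we obtain
\[
\big(\widetilde L^2+2N\varphi^2/r^2\big)(\varphi y)=\lambda^2\varphi y .
\]
Now $\widetilde L(\varphi y)=-\varphi(y'-2\sigma y)'$. Also $\widetilde L^2\varphi=-2AL\varphi'=2V''\varphi$, because $L\varphi'=-V'\varphi$. Expanding,
\[
\varphi\widetilde L^2(\varphi y)=(\varphi^2y'')''-6(\varphi^2\sigma'y')'+2V''\varphi^2y .
\]
In view of \eqref{Vid}, we arrive at
\begin{equation}\label{fourth}
(\varphi^2y'')''-6(\varphi^2\sigma'y')'=(\lambda^2+4V'/r)\varphi^2y .
\end{equation}

After division by $\varphi^2$, the coefficients of \eqref{fourth} converge as $r\to\infty$. The limiting characteristic equation is $(\mu^2-2k\mu)^2=\lambda^2$, with the four roots $k\pm\sqrt{\omega\pm\lambda}$. We use Perron's theorem \cite[Ch.~X, \S11]{Ha}: if $Y'=(B_0+o(1))Y$ and $Y\neq0$, then $r^{-1}\log|Y|$ tends to the real part of an eigenvalue of $B_0$, and the spectral components of $Y$ belonging to other real parts are $o(|Y|)$.

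Suppose $y\not\equiv0$. We have $y=O(e^{(k-\alpha)r})$, and by \eqref{fourth} so are its first three derivatives. The only root with real part at most $k-\alpha$ is $\mu_1=k-\sqrt{\omega+\lambda}<0$. Hence $y^{(j)}/y\to\mu_1^j$ for $j\le3$. After a change of sign, the functions
\[
Y_0=y,\qquad Y_1=-y',\qquad Y_2=\varphi^2y'',\qquad Y_3=-Y_2'+6\varphi^2\sigma'y'
\]
are all positive for large $r$. They satisfy
\[
Y_0'=-Y_1,\quad Y_1'=-\varphi^{-2}Y_2,\quad Y_2'=-Y_3-6\varphi^2\sigma'Y_1,\quad Y_3'=-(\lambda^2+4V'/r)\varphi^2Y_0 .
\]
Since $\sigma'\ge0$ and $V'>0$, they remain positive and decreasing on all of $(0,\infty)$. This contradicts $y(0)=0$. So $y=0$, and \eqref{pm} gives $p=m=0$.
\end{proof}

\begin{lem}[Generalized eigenfunctions]\label{geneig}
Let $N,\lambda,\alpha$ be as in Lemma \ref{nofast}.
\begin{itemize}
\item[(i)] The kernel of $\cL-\lambda$ in $X^2_{-\alpha}$ is spanned by one real function $\Psi_\lambda$, independent of $\alpha$. Locally it can be chosen analytic in $(N,\lambda)$.
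\item[(ii)] We have $\psi^-_\lambda\in X^2_{\alpha'}$ for all $\alpha'<k$, and $\langle p_\lambda,\varphi\rangle=0$. If $N>0$, also $\langle m_\lambda,\partial_Nq\rangle=0$. For $\lambda$ in a compact subset of $(\omega,\infty)$, the functions $\psi^+_\lambda$ and $(\psi_\lambda^+)'$ are uniformly bounded.
\item[(iii)] Let $\widetilde K_\lambda=K-K(L+K+\lambda)^{-1}K$. Then, locally uniformly in $\lambda$,
\begin{equation}\label{lower}
\|g\|_{X_\alpha}\lesssim\|(L-\lambda+\widetilde K_\lambda)g\|_{X_\alpha},\qquad g\in X^2_\alpha .
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
On $X^2_{-\alpha}$ the operator $\cL-\lambda$ has index $1$, and it is onto by Lemma \ref{nofast} and duality. Its kernels are therefore one-dimensional, and they are nested as $\alpha$ varies. Appending a linear functional that does not vanish on the kernel gives an analytic family of isomorphisms. This proves (i).

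For (ii), note that $\psi^-_\lambda=-(L+K+\lambda)^{-1}K\psi^+_\lambda$, and pair the equations \eqref{pm} with $\partial_Nq$ and $\varphi$ respectively. The uniform bound follows from Gronwall's inequality for $|(\psi^+_\lambda)'|^2+(\lambda-\omega-V)|\psi_\lambda^+|^2$, since $V'$ and $Kp_\lambda$ are integrable on $(1,\infty)$.

On $X^2_\alpha$ the operator $\cL-\lambda$ is Fredholm and injective, hence bounded below. Applying it to $(g,-(L+K+\lambda)^{-1}Kg)$ gives (iii).
\end{proof}

\begin{lem}[Internal modes]\label{modes}
For $0\le N<2$, the eigenvalues of $\cL$ in $(0,\omega)$ form an infinite sequence
\[
\omega/2<\lambda_2<\lambda_3<\dots\longrightarrow\lambda_\infty:=\omega .
\]
They are algebraically simple and analytic in $N\in[0,2)$, and $\lambda_j(0)=1-j^{-2}$. For $N>0$, the generalized kernel of $\cL$ is spanned by $(q,-q)$ and $(\partial_Nq,\partial_Nq)$.
\end{lem}

\begin{proof}
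Let $Lg=\mu g$ with $0<\mu<\omega$ and $0\ne g\in L^2$. Then $Ag=O(r^2)$ at the origin and $\widetilde LAg=\mu Ag$. By Lemma \ref{shape},
\[
\sigma^2+\sigma'\ge\sigma^2+(k-\sigma)^2\ge\omega/2,
\]
so $\mu>\omega/2$. Thus $L\ge\mu_2$ on $\varphi^\perp$ for some $\mu_2>\omega/2$.

For an eigenvector of $\cL$ with eigenvalue $\lambda\in(0,\omega)$ we have $0\neq p\perp\varphi$, and by \eqref{pm}
\[
\mu_2\|p\|^2\le\langle(L+2K)p,p\rangle=\lambda\langle m,p\rangle=\lambda^2\langle L^{-1}p,p\rangle\le\lambda^2\mu_2^{-1}\|p\|^2 .
\]
Hence $\lambda>\omega/2$ and $\langle\sigma_3\Psi,\Psi\rangle=\langle m,p\rangle>0$. The latter excludes Jordan blocks, and the eigenspace is one-dimensional by Lemma \ref{geneig}.

Next, $\mathcal B=L^{1/2}(L+2K)L^{1/2}$ is self-adjoint with essential spectrum $[\omega^2,\infty)$. If $\mathcal Bg=\lambda^2g$ with $\lambda>0$, then $p=L^{1/2}g$ and $m=\lambda^{-1}(L+2K)p$ solve \eqref{pm}. Let $\phi$ be a fixed bump function, rescaled to $[R,2R]$ and normalized in $L^2$. For $g=L^{1/2}\phi$ and large $R$,
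\[
\langle(\mathcal B-\omega^2)g,g\rangle\le\langle(L^3-\omega^2L)\phi,\phi\rangle+C\|e^{-kr/2}L\phi\|^2=2\omega^2\langle V\phi,\phi\rangle+O(R^{-2})<0 .
\]
The middle expression is additive over disjoint supports. By the min-max principle there are infinitely many eigenvalues.

The $j$-th eigenvalue is thus defined for every $N\in[0,2)$. Being simple and isolated, it is analytic, and so is its eigenprojection \cite[Ch.~VII]{Ka}. At $N=0$ we have $L=H+1$ and $K=0$. The last claim follows from \eqref{dq}: $L+2K$ is invertible, $\ker L=\mathbb Cq$, and $\partial_Nq$ is not in the range of $L$.
\end{proof}

Near a compact subset of $(-\omega,\omega)$, the family $\cL-\lambda$ has index zero on $X^2_{\alpha'}$ for small $|\alpha'|$. By the analytic Fredholm theorem and duality, its resolvent is meromorphic there on these spaces too, with the same poles and principal parts as on $L^2$.

\subsection{The Fermi golden rule}
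For $\lambda=\lambda_j$, $2\le j\le\infty$, and also for all $\lambda$ near $\omega$, we define
\begin{equation}\label{Gamma}
\Gamma(N,\lambda)=\int_0^\infty\Phi[\varphi p_\lambda]\big(\psi^+_\lambda\psi^+_{2\lambda}+\psi^-_\lambda\psi^-_{2\lambda}\big)+\Phi[\psi^+_\lambda\psi^-_\lambda]\,\varphi\,p_{2\lambda}\,dr .
\end{equation}
In these cases $\Psi_\lambda,\Psi_{2\lambda}\in X^2_{-k/10}$. Since $p_\lambda\perp\varphi$, we have $\Phi[\varphi p_\lambda]=\int_r^\infty(s^{-1}-r^{-1})\varphi p_\lambda\,ds=O(e^{-4kr/5})$, and the integral converges. Its vanishing does not depend on the normalizations.

\begin{definition}
A mass $N\in[0,2)$ is \emph{generic} if $\Gamma(N,\lambda_j)\neq0$ for all $2\le j\le\infty$. We let $\mathcal Z=\{N/2:\ N\text{ is not generic}\}$.
\end{definition}

\begin{prop}\label{generic}
The set $\mathcal Z$ is countable, closed in $[0,1)$, and does not contain $0$.
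\end{prop}

\begin{proof}
Lemma \ref{hydrogen} shows that $N=0$ is generic. For each $j\le\infty$, the function $\Gamma(N,\lambda_j(N))$ is analytic on $[0,2)$, up to local nonvanishing normalizing factors. Its zeros are therefore isolated, and $\mathcal Z$ is countable.

Let $N_\nu\to N<2$ and $\Gamma(N_\nu,\lambda_{j_\nu}(N_\nu))=0$. Along a subsequence, either $j_\nu$ is constant, or $j_\nu\to\infty$ and then $\lambda_{j_\nu}(N_\nu)\to\omega_N$. In both cases $N$ is not generic, by continuity.
\end{proof}

\section{Decomposition of the equation and local decay}\label{secdec}
We now fix a generic $N\in(0,2)$ and set $\alpha=k/10$. Implicit constants may depend on $N$. The symbols $q,\omega,L,K,\cL$ refer to this mass, and a subscript $a$ refers to a nearby mass $a$. The functions $q_a,\partial_aq_a,\partial_a^2q_a$ are bounded in $X^2_{9\alpha}$.

\subsection{The singular and the regular part}
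Let $\|f(0)-q\|_{H^1}\lesssim\e$. By \eqref{Eid} and the conservation laws, $\langle Lf,f\rangle\lesssim\e^2$ and $\|f\|^2=N+O(\e)$ for all times. So $f(t)$ stays within $O(\e)$ of the circle $\{e^{i\theta}q\}$ in $H^1$. By \eqref{dq} and the implicit function theorem, there are $C^1$ functions $a,\theta$ with
\[
f=e^{-i\theta}(q_a+v),\qquad\Re\langle v,q_a\rangle=\Im\langle v,\partial_aq_a\rangle=0,\qquad|a-N|+\|v\|_{H^1}\lesssim\e .
\]
Let $\widetilde\Phi[\rho](r)=-\int_1^rs^{-2}\big(\int_0^s\rho\big)ds$, which equals $\Phi[\rho](r)-\Phi[\rho](1)$ for integrable $\rho$. Define
\[
\Phi_1=\Phi[2q_a\Re v],\qquad\Phi_2=\widetilde\Phi[|v|^2],\qquad\gamma=\Phi[|v|^2](1),\qquad\beta=\gamma-\omega_a-\dot\theta .
\]
Then \eqref{radial} becomes
\begin{equation}\label{veq}
Dv=L_av+(\beta+\Phi_1+\Phi_2)(q_a+v)-i\dot a\,\partial_aq_a .
\end{equation}
Let $n(t)=\|\jr^{-3}v\|^2$. Since $\int q_a\Re v=0$, we have
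\[
|\Phi_1|\lesssim\jr^3e^{-9\alpha r}n^{1/2},\qquad|\Phi_2|\lesssim(r^{-1}+r^5)\,n .
\]
When the orthogonality conditions are differentiated, the linear terms cancel by \eqref{dq}. What remains is
\begin{align*}
\dot a\big(\tfrac12-\Re\langle v,\partial_aq_a\rangle\big)-\beta\Im\langle v,q_a\rangle&=\Im\langle(\Phi_1+\Phi_2)v,q_a\rangle,\\
\beta\big(\tfrac12+\Re\langle v,\partial_aq_a\rangle\big)-\dot a\Im\langle v,\partial_a^2q_a\rangle&=-\Re\langle(\Phi_1+\Phi_2)v+\Phi_2q_a,\partial_aq_a\rangle .
\end{align*}
We define the long-range potential and the regular part by
\begin{align*}
U(t,r)&=\Phi[q_a^2](r)+\Phi[|v|^2](\max(r,1)),\\
\cN&=(\Phi_1+\one_{r<1}\Phi_2)v+(\Phi_2+\beta)q_a-i\dot a\,\partial_aq_a .
\end{align*}
The relations above and Hardy's inequality give
\begin{equation}\label{Nbound}
|\dot a|+|\beta|+\|\cN\|_{X_{8\alpha}}\lesssim n .
\end{equation}

To work with finite quantities we truncate in time. Fix $T\ge1$. Multiply $v$ by a smooth cutoff equal to $1$ on $[-T,T]$ and to $0$ outside $[-T-1,T+1]$. For $\pm t>T$ put $a(t)=a(\pm T)$, $\beta=0$ and $\cN=0$. Define $U$ and $\gamma$ by the formulas above, and continue $\theta$ by $\dot\theta=\gamma-\omega_a-\beta$. Let $\one_T$ be the indicator function of $\{T\le|t|\le T+1\}$, and redefine
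\[
n=\|\jr^{-3}v\|^2+\one_T .
\]
We use these truncated objects until Section \ref{secconv}, and all estimates are uniform in $T$.

Set $(\eta,\eta^*,\cM,\cM^*)=e^{-i\theta}(v,\bar v,\cN,\bar\cN)$. By \eqref{veq},
\begin{align}
D\eta&=(H+U)\eta+S,\qquad S:=K_a(\eta+\eta^*)+\cM+\cR,\label{eta}\\
D\eta^*&=-(H+U+2\omega_a-2\gamma+2\beta)\eta^*-K_a(\eta+\eta^*)-\cM^*-\cR^*,\label{etastar}
\end{align}
where the truncation errors satisfy $\|\cR\|+\|\cR^*\|\lesssim\one_T$. The singular part is $U\eta$. Note that $\|S-\cR\|_{X_{8\alpha}}\lesssim n^{1/2}$. With $W=-2/r+U$ and $c_0=1-N/2$, we have for small $\e$
\begin{equation}\label{W}
c_0/r\le-W\le2/r,\qquad c_0/r^2\le W'\le2/r^2 .
\end{equation}

We also need $\partial_tU$. We have $\partial_t(q_a^2+|\eta|^2)=-2\partial_r\Im(\bar\eta\eta')+\rho$, where $\rho=\partial_tq_a^2+2\Im(\bar\eta S)$ is bounded in $L^1$. When $\one_T=0$, mass conservation gives $\int\rho=0$, and moreover $\|e^{\alpha r}\rho\|_{L^1}\lesssim n$. Therefore
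\begin{equation}\label{Ut}
\partial_tU=\cJ+O\big(e^{-\alpha r}n+\jr^{-1}\one_T\big),\qquad\cJ(t,r)=-2\int_{\max(r,1)}^\infty\Im(\bar\eta\eta')\frac{ds}{s^2}=O(\jr^{-2}).
\end{equation}

\subsection{Local decay at large distances}
For functions of time let
\[
\|g\|_{p,\tau}=\Big(\sum_{j\in\mathbb Z}\|g\|^2_{L^p(j\tau,(j+1)\tau)}\Big)^{1/2}.
\]
Translations change these norms by a bounded factor. For $\tau\le\tau'$ we have
\begin{equation}\label{amalgam}
\begin{gathered}
\|g\|_{1,\tau}\lesssim\|g\|_{1,\tau'}\lesssim(\tau'/\tau)^{1/2}\|g\|_{1,\tau},\qquad\|g\|_{\infty,\tau}\lesssim(\tau'/\tau)^{1/2}\|g\|_{\infty,\tau'},\\
\|g\|_{\infty,\tau}\le\tau^{-1}\|g\|_{1,\tau}+\|\dot g\|_{1,\tau},\qquad\|g_1g_2\|_{L^1}\le\|g_1\|_{1,\tau}\|g_2\|_{\infty,\tau}.
\end{gathered}
\end{equation}
For a large constant $R_1$, fixed in Lemma \ref{obs}, our main quantity is
\[
F=1+\|G_0\|_{1,1},\qquad G_0(t)=\int_0^{R_1}|\eta'|^2\,dr .
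\]
Sections \ref{secdec}--\ref{secreg} prove the following a priori bound.

\begin{prop}\label{mainprop}
There are $\e_0,C>0$ such that $F\le C$ whenever $\e\le\e_0$ and $T\ge1$.
\end{prop}

For $R\ge1$ let $\phi_R=\phi(r/R)^2$, where $\phi$ is a smooth cutoff equal to $1$ on $[0,2]$ and to $0$ beyond $4$. Set
\[
G_R=\one_T+\int_0^\infty\Big(\frac{|\eta'|^2}{R+r}+\frac{|\eta|^2}{r^2}\Big)\Big(1+\frac rR\Big)^{-4}dr,\qquad M_R=\int\phi_R|\eta|^2 .
\]
Note that $n\lesssim G_R\lesssim1$ and $\int_0^{4R}(|\eta'|^2+|\eta|^2/r)\lesssim RG_R$.

\begin{lem}\label{obs}
If $R_1$ is large enough, then for all $R\ge1$
\begin{gather}
\|G_R\|_{1,R^{3/2}}\lesssim R^{3/4}F,\qquad\|M_R\|_{\infty,R^{3/2}}\lesssim R^{5/4}F,\label{obs1}\\
\|n\|_{\infty,1}+\|\partial_tU\|_{L^2_tL^\infty_r}+\|\dot\gamma\|_{L^2}\lesssim F .\label{obs2}
\end{gather}
\end{lem}

\begin{proof}
Let $b=b_0(r)(1+r/R)^{-4}$, where $b_0$ is a smooth cutoff vanishing near $0$ and equal to $1$ on $[1,\infty)$. The local momentum $I_R=\int b\Im(\bar\eta\eta')$ satisfies
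\[
\dot I_R=\int\Big(2b'|\eta'|^2-\tfrac12b'''|\eta|^2-bW'|\eta|^2\Big)+\Re\int\bar S(2b\eta'+b'\eta).
\]
For $r\ge1$ we have $b'=-4b/(R+r)$ and $b'''=-120b/(R+r)^3$. By \eqref{W}, the term with $b'''$ is absorbed by the term with $W'$ once $R\ge R_0$, for a fixed $R_0$. The contribution of $r\le1$ to the first integral is $O(G_0)$ by Hardy's inequality. Given $\delta>0$, for large $R_1$ the last integral is at most $\delta G_{R_0}+C_\delta(G_0+\one_T)$. Hence, for $R\ge R_0$,
\[
G_R\le-C\dot I_R+C\delta G_{R_0}+C_\delta(G_0+\one_T).
\]
A dyadic decomposition in $r$ also gives
\[
|I_R|\lesssim\sum_{j\ge0}2^{-4j}(2^jR)^{3/2}G_{2^jR}.
\]

Let $\tau_R=C_1R^{3/2}$ and $\Xi=\sup_{R\ge R_0}\tau_R^{-1/2}\|G_R\|_{1,\tau_R}$, which is finite because of the truncation. We integrate the differential inequality against cutoffs adapted to the intervals of length $\tau_R$, and take the $\ell^2$ norm. By \eqref{amalgam},
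\[
\tau_R^{-1/2}\|G_R\|_{1,\tau_R}\lesssim\tau_R^{-3/2}\|I_R\|_{1,\tau_R}+\delta\,\Xi+C_\delta F\lesssim\Big(C_1^{-1}\sum_{j\ge0}2^{-4j+9j/4}+\delta\Big)\Xi+C_\delta F .
\]
Taking $C_1$ large and $\delta$ small yields $\Xi\lesssim F$. This is the first bound in \eqref{obs1}; the range $1\le R\le R_0$ follows from $R=R_0$.

Next, $M_R\lesssim R^2G_R$ and $|\dot M_R|\lesssim R^{-1}\int_0^{4R}|\eta||\eta'|+n\lesssim R^{1/2}G_R$. The second bound in \eqref{obs1} follows by \eqref{amalgam}. It implies $\|M_R\|_{\infty,1}\lesssim R^2F$, and we have $n\lesssim\one_T+\sum_RR^{-6}M_R$. Finally,
\[
\|\cJ\|_{L^2_tL^\infty_r}\lesssim\sum_RR^{-2}\|M_R\,RG_R\|_{L^1}^{1/2}\lesssim\sum_RR^{-1/2}F .
\]
Together with \eqref{Ut} and \eqref{Nbound}, this proves \eqref{obs2}.
\end{proof}

\section{Estimates for the singular part}\label{secsing}

\subsection{Approximate commutation}
For $\chi\in C_c^\infty(0,\infty)$ we write
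\[
\chi(D)g(t)=\int\check\chi(h)g(t+h)\,dh,\qquad|\chi|_*=\int|h|\jh|\check\chi(h)|\,dh .
\]
Let $\Delta_hg=g(\cdot+h)-g$.

\begin{lem}\label{comm}
For $\chi\in C_c^\infty(0,\infty)$ and $R\ge1$,
\begin{align}
\|[\chi(D),U]\eta\|_{L^2_{t,r}}&\lesssim|\chi|_*\,\e F,\label{comm1}\\
\|[\chi(D),U]\eta\|_{L^2(\R\times[R,2R])}&\lesssim|\chi|_*\,R^{-3/4}F .\label{comm2}
\end{align}
The bound \eqref{comm1} also holds with $\eta^*$ in place of $\eta$, and with $\omega_a$, $\gamma$ or $K_a$ in place of $U$. For $K_a$ it holds in $L^2_tX_{8\alpha}$.
\end{lem}

\begin{proof}
We have
\begin{equation}\label{commid}
[\chi(D),U]\eta(t)=\int\check\chi(h)\int_0^h\partial_tU(t+h')\,\eta(t+h)\,dh'dh .
\end{equation}
So \eqref{comm1} and its variants follow from \eqref{obs2} and \eqref{Nbound}. The error term in \eqref{Ut} contributes $|\chi|_*(e^{-\alpha R}F+R^{-1})$ to \eqref{comm2}, and we may replace $\partial_tU$ by $\cJ$.

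Since $\chi'(0)=0$ we have $\int h\check\chi(h)\,dh=0$. We may therefore subtract $\cJ(t)\eta(t)$ from the integrand in \eqref{commid}. It then suffices to show, for $|h'|\le|h|$, that
\begin{equation}\label{commgoal}
\big\|\cJ(\cdot+h')\Delta_h\eta+\eta\,\Delta_{h'}\cJ\big\|_{L^2(\R\times[R,2R])}\lesssim\jh R^{-3/4}F .
\end{equation}

\emph{Step 1: time differences.} Let
\[
d_{R,h}=\int\phi_R|\Delta_h\eta|^2,\qquad\bar G(t)=G_R(t)+G_R(t+h)+\Big|\int_t^{t+h}G_R\Big| .
\]
Integrate \eqref{eta} over $[t,t+h]$ and pair the result with $\phi_R\Delta_h\eta(t)$. After one integration by parts this gives $d_{R,h}\lesssim\jh R\bar G$. Next,
\[
D\Delta_h\eta=(H+U(t+h))\Delta_h\eta+(\Delta_hU)\eta+\Delta_hS,
\]
and $|\Delta_hU|\lesssim|h|\jr^{-2}+|\int_t^{t+h}\one_T|$ by \eqref{Ut}. The local mass identity for this equation gives
\[
|\dot d_{R,h}|\lesssim R^{-1}d_{R,h}^{1/2}(R\bar G)^{1/2}+\jh\bar G\lesssim\jh\bar G .
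\]
By \eqref{amalgam} and \eqref{obs1}, $\|d_{R,h}\|_{\infty,R^{3/2}}\lesssim\jh^2R^{3/4}F$. Hence, for any shift $h''$,
\begin{equation}\label{dG}
R^{-3/2}\big\|\big(d_{R,h}\,G_R(\cdot+h'')\big)^{1/2}\big\|_{L^2_t}\lesssim\jh R^{-3/4}F .
\end{equation}

\emph{Step 2: proof of \eqref{commgoal}.} Let $r\in[R,2R]$. Since $\|\eta\|\lesssim1$, we have $|\cJ|\lesssim\sum_{R'\ge R}R'^{-3/2}G_{R'}^{1/2}$. Also $\|\Delta_h\eta\|^2_{L^2(R,2R)}\le d_{R',h}$ for $R'\ge R$. So the first term in \eqref{commgoal} is bounded by summing \eqref{dG} over $R'$.

For the second term put $g=\Delta_{h'}\eta$, so that $\Delta_{h'}(\bar\eta\eta')=\bar g\,\eta'(t+h')+\bar\eta(t)g'$. We integrate by parts to remove the derivative from $g$, and obtain
\[
|\Delta_{h'}\cJ(t,r)|\lesssim R^{-2}|\eta(t,r)||g(t,r)|+\sum_{R'\ge R}R'^{-3/2}\big(G_{R'}(t)+G_{R'}(t+h')\big)^{1/2}d_{R',h'}^{1/2}.
\]
Multiply by $\eta$ and take the norm in $L^2(R,2R)$. For the sum use $\|\eta\|\lesssim1$. For the boundary term use $\|\eta\|_{L^\infty(0,2R)}^2\lesssim(RG_R)^{1/2}$. In both cases \eqref{dG} applies.
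\end{proof}

\subsection{Improved local decay for the radiation}
Let $0<c\le1$. We call a real $\chi\in C_c^\infty(\R)$ \emph{$c$-admissible} if it is supported in $[c,\infty)$ and $|\chi^{(j)}(E)|\le C_jE^{-j}$ for all $j$. A subscript $c$ indicates dependence on $c$ and on the $C_j$, but not on the size of the support. For such $\chi$ we have $|\check\chi(h)|\lesssim_{c,j}|h|^{-1}\jh^{-j}$. So $|\chi|_*\lesssim_c1$, and $\chi(D)$ is bounded on polynomially weighted $L^2_t$ spaces.

Let $\zeta=\chi(D)\eta$ and $\zeta^*=\chi(D)\eta^*$. Both belong to $L^2_t(H^2\cap H^1_0)$. Define
\[
Y=\|(\zeta,\zeta^*)\|_{L^2_tX_{-\alpha}},\qquad\Pi(r)=\int_\R\big(|\zeta'|^2+\bar\zeta D\zeta-W|\zeta|^2\big)\,dt .
\]
By \eqref{W},
\begin{equation}\label{Pilower}
\Pi(r)\ge\|\zeta'(r)\|_{L^2_t}^2+\big(\inf\operatorname{supp}\chi+c_0/r\big)\|\zeta(r)\|^2_{L^2_t}.
\end{equation}

\begin{prop}\label{smooth}
There is $\e_0>0$, independent of $c$ and $\chi$, such that for $\e\le\e_0$ and $c$-admissible $\chi$,
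\begin{equation}\label{smooth1}
Y\lesssim_cF,\qquad\Pi(r)^{1/2}\lesssim_c1+\jr^{-1/4}F\quad(r>0).
\end{equation}
If in addition $\operatorname{supp}\chi\subset[\Lambda,\infty)$, then $Y\lesssim_c\Lambda^{-1/2}F$.
\end{prop}

\begin{proof}
\emph{Step 1: the flux.} We have $\zeta''=(W-D)\zeta+\cG+\chi(D)\cR$, where
\[
\cG=[\chi(D),U]\eta+[\chi(D),K_a](\eta+\eta^*)+K_a(\zeta+\zeta^*)+\chi(D)\cM .
\]
Consequently
\[
\Pi'=2\Re\int(\cG+\chi(D)\cR)\bar\zeta'\,dt-\int W'|\zeta|^2dt .
\]
Let $w=1$ on $(0,\frac14]$, and $w'/w=2/(r(cr+c_0))$ for $r>\frac14$. Then $1\le w\le\min(C_c,C\jr^{2/c_0})$. By \eqref{W} and \eqref{Pilower}, $w'\Pi\ge w\int W'|\zeta|^2dt$ for $r>\frac14$. Since $\zeta(t,0)=0$, we also have $\int_0^{1/4}\!\int W'|\zeta|^2\le\frac12\sup\Pi$. The truncation error satisfies
\[
\int_0^\infty\Big|\int\chi(D)\cR\,\bar\zeta'\,dt\Big|\,dr\le\|\cR\|_{L^2_{t,r}}\|\one_T\chi^2(D)\eta'\|_{L^2_{t,r}}\lesssim_c1 .
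\]
The function $\Pi$ is bounded and tends to $0$ at infinity. Integrating $(w\Pi)'$ from infinity, we get
\[
\sup_{s\ge r}(w\Pi)^{1/2}\le C_c+C\int_r^\infty w^{1/2}\|\cG(s)\|_{L^2_t}\,ds
\]
for $r\ge\frac14$ and for $r=0$. By Lemma \ref{comm}, \eqref{Nbound} and \eqref{obs2},
\begin{equation}\label{flux}
\Pi(r)^{1/2}\le C_c\big(1+\jr^{-1/4}F\big)+Ce^{-7\alpha r}Y,
\end{equation}
with $C$ independent of $c$ and $\chi$. It remains to bound $Y$.

\emph{Step 2: frozen coefficients.} Apply $\chi(D)$ to \eqref{eta} and \eqref{etastar}, and use \eqref{comm1}. The coefficients differ by $O(\e)$ from their values at $(a,v)=(N,0)$. Hence
\begin{equation}\label{frozen}
(D+\omega-\cL)\begin{pmatrix}\zeta\\ \zeta^*\end{pmatrix}=\chi(D)\begin{pmatrix}\cM\\-\cM^*\end{pmatrix}+\cG_0,\qquad\|\cG_0\|_{L^2_tX_{-\alpha}}\le C_c(1+\e F)+C\e Y .
\end{equation}
Take the Fourier transform in time, so that $D+\omega$ becomes a number $\lambda\ge\omega$. We solve the second equation for $\zeta^*$ by \eqref{ell}, and insert the result in the first. In the norm of $L^2_tX_{-\alpha}$ we find
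\begin{equation}\label{reduced}
\big\|\lambda\big(\zeta^*+(L+K+\lambda)^{-1}K\zeta\big)\big\|+\big\|(L-\lambda+\widetilde K_\lambda)\zeta\big\|\le C_cF+C\e Y .
\end{equation}
In particular $Y\le C\|\zeta\|_{L^2_tX_{-\alpha}}+C_cF$ for small $\e$.

\emph{Step 3: high energies.} If $\operatorname{supp}\chi\subset[\Lambda,\infty)$, then \eqref{Pilower}, \eqref{flux} and \eqref{reduced} give
\[
Y\le\Lambda^{-1/2}(C_cF+CY).
\]
This proves $Y\lesssim_cF$ when $\Lambda\ge\Lambda_0$, for a fixed $\Lambda_0$. It also reduces the last claim of the proposition to \eqref{smooth1}. Splitting $\chi$ in two, we may now assume $\operatorname{supp}\chi\subset[c,2\Lambda_0]$.

\emph{Step 4: bounded energies.} Let $\vartheta_B$ be a smooth cutoff equal to $1$ on $[0,B]$ and to $0$ beyond $B+1$. We apply \eqref{lower}, which is uniform for $\lambda\in[\omega,\omega+2\Lambda_0]$, to $\vartheta_B\zeta$. The term $[L,\vartheta_B]\zeta$ is controlled by \eqref{flux} and \eqref{Pilower}, and so is $(1-\vartheta_B)\zeta$. Since $\widetilde K_\lambda:X_{-8\alpha}\to X_{8\alpha}$ is bounded, $[\widetilde K_\lambda,\vartheta_B]$ has norm $O(e^{-7\alpha B})$ from $X_{-\alpha}$ to $X_\alpha$. With \eqref{reduced} we obtain
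\[
Y\le C_{c,B}F+C\big(e^{-5\alpha B}+\e\,e^{2\alpha B}\big)Y .
\]
We choose $B$ large and then $\e_0$ small. Neither choice depends on $c$ or $\chi$.
\end{proof}

By approximation, the bounds \eqref{smooth1} extend to smooth cutoffs supported in $[c,\infty)$ and equal to $1$ near $+\infty$.

\section{Estimates for the regular part}\label{secreg}

\subsection{Testing against the generalized eigenfunctions}
Fix a real $\chi\in C_c^\infty(0,\infty)$ equal to $1$ near $[2\lambda_2-\omega,\omega]$. This is possible by Lemma \ref{modes}. Normalize $\Psi_\lambda$ smoothly for $\lambda>\omega$, and define
\[
\cT(t)=\int_0^\infty\chi(D)\big(\psi^+_{D+\omega}(r)\,\cM+\psi^-_{D+\omega}(r)\,\cM^*\big)\,dr .
\]
This is the distorted Fourier transform of the regular part, restricted to the energy shell.

\begin{lem}\label{test}
For every $B\ge1$ we have $\|\cT\|_{L^2}\le CB^{-1/4}F+C_B(1+\e F)$.
\end{lem}

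\begin{proof}
Take the Fourier transform of \eqref{frozen} in time and pair it with $\vartheta_B\sigma_3\Psi_\lambda$. By \eqref{Nbound} and Proposition \ref{smooth}, the right-hand side is the transform of $\cT$, up to an error of size $Ce^{-\alpha B}F+C_B(1+\e F)$ in $L^2$.

The left-hand side is the pairing of $\sigma_3(\zeta,\zeta^*)$ with $[\vartheta_B,\cL]\Psi_\lambda$. By Lemma \ref{geneig}(ii), $[\vartheta_B,L]\psi_\lambda^+$ is bounded, and it is supported in $[B,B+1]$. It contributes $O(1+B^{-1/4}F)$ by \eqref{smooth1}. All the other terms of $[\vartheta_B,\cL]\Psi_\lambda$ are $O(e^{-\alpha B})$ in $X_\alpha$, and contribute $O(e^{-\alpha B}Y)$.
\end{proof}

\subsection{A rigidity lemma}
\begin{lem}\label{rigid}
Let $\xi\in L^2_{\rm loc}(\R;H^1_{\rm loc}[0,\infty))$ solve $D\xi=L\xi+K(\xi+\bar\xi)$, with $\xi(t,0)=0$ and
\[
\|\jr^{-3}\xi(t)\|\lesssim\jt^{1/2},\qquad\Re\langle\xi,q\rangle=\Im\langle\xi,\partial_Nq\rangle=0 .
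\]
Assume that $\xi$ and $\bar\xi$ have time spectrum in $(-\infty,\omega]$. Let $\cN_0=\Phi[2q\Re\xi]\xi+\widetilde\Phi[|\xi|^2]q$, and assume that
\begin{equation}\label{norad}
\int_0^\infty\chi(D-\omega)\big(\psi^+_D\,\cN_0+\psi^-_D\,\bar\cN_0\big)\,dr=0\quad\text{in }\mathcal S'(\R).
\end{equation}
Then $\xi=0$.
\end{lem}

\begin{proof}
The pair $\vec\xi=(\xi,\bar\xi)$ has spectrum in $[-\omega,\omega]$, so it is smooth in $t$. Let $\varpi\in C_c^\infty(-\omega,\omega)$, and let $P$ be the sum of the Riesz projections of $\cL$ for the eigenvalues in $\operatorname{supp}\varpi$. By the observation after Lemma \ref{modes}, $\varpi(\lambda)(\lambda-\cL)^{-1}(1-P)$ is a smooth multiplier on $X_{-\alpha'}$ for small $\alpha'>0$. Applying it to $(D-\cL)\vec\xi=0$ gives $\varpi(D)(1-P)\vec\xi=0$.

The projection of $\vec\xi$ at the eigenvalue $0$ vanishes by the orthogonality conditions. Its projection at $\lambda_j$ has the form $z_je^{-i\lambda_jt}\Psi_{\lambda_j}$. We distinguish two cases.

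If some $z_j$ is nonzero, let $j$ be the least such index. Then
\begin{equation}\label{split}
\vec\xi=z_je^{-i\lambda_jt}\Psi_{\lambda_j}+\vec\xi_++\vec\xi_-,
\end{equation}
where $\vec\xi_+$ has spectrum in $[\lambda_{j+1},\omega]$ and $\vec\xi_-$ has spectrum in $[-\omega,0]$.

If all the $z_j$ vanish, the spectrum of $\vec\xi$ is contained in $\{\pm\omega\}$. Its component at $\omega$ is then $e^{-i\omega t}$ times a polynomial in $t$, which is constant by the growth bound. By Lemma \ref{geneig}(i), this constant is $z_\infty\Psi_\omega$ for some $z_\infty$. So \eqref{split} holds with $j=\infty$ and $\vec\xi_+=0$, and $z_\infty\neq0$ unless $\xi=0$.

Insert \eqref{split} in $\cN_0$ and $\bar\cN_0$, which are quadratic in $\vec\xi$. Products involving $\vec\xi_-$ have spectrum in $(-\infty,\omega]$. The remaining products involving $\vec\xi_+$ have spectrum in $[\lambda_j+\lambda_{j+1},\infty)$. Since $2\lambda_j>\omega$, only the square of the first term of \eqref{split} contributes near the frequency $2\lambda_j$. In that term $\widetilde\Phi$ may be replaced by $\Phi$, because $p_{2\lambda_j}\perp q$. Thus \eqref{norad} gives
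\[
z_j^2\sqrt N\,\Gamma(N,\lambda_j)=0 .
\]
As $N$ is generic, $z_j=0$. Hence $\xi=0$.
\end{proof}

\subsection{Proof of Proposition \ref{mainprop}}
Suppose that the proposition fails. Then there is a sequence of truncated solutions along which $\e\to0$ and $F\to\infty$. We omit its index and pass to subsequences freely. By Lemma \ref{test}, $\|\cT\|_{L^2}\le\delta F$ for some positive numbers $\delta\to0$.

\emph{Step 1: choice of a time interval.} For $l\ge0$, let $\chi_l$ be a smooth cutoff equal to $0$ below $2^{-l-1}$ and to $1$ above $2^{-l}$. By Proposition \ref{smooth}, the function
\[
y_l(t)=\|\chi_l(D)\eta\|^2_{X^1_{-\alpha}}+\|\chi_l(D)\eta^*\|^2_{X_{-\alpha}}
\]
satisfies $\int y_l\le C_lF^2$. For $i\in\mathbb Z$ put $\ell_i^2=\int_i^{i+1}G_0$ and
\[
b_i=\sup_{[i,i+1]}n^2+\Big(\int_i^{i+1}G_1\Big)^2+\int_i^{i+1}\Big(\delta^{-2}|\cT|^2+\sum_l2^{-l}C_l^{-1}y_l\Big).
\]
By Lemma \ref{obs}, $\sum_ib_i\lesssim F^2\lesssim\sum_i\ell_i^4$. So there is $i_0$ such that $\ell:=\ell_{i_0}>0$ and
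\begin{equation}\label{good}
\sum_i\langle i-i_0\rangle^{-2}b_i\lesssim\ell^4 .
\end{equation}
After a time translation and a phase rotation, $i_0=0$ and $\theta(0)=0$. Note that $\ell\lesssim\e\to0$, that $a\to N$, and that $\theta(t)\to-\omega t$ locally uniformly.

\emph{Step 2: the limit.} By \eqref{good}, $n(t)\lesssim\ell^2\jt$, and $v/\ell$ is bounded in $L^2_{\rm loc}H^1_{\rm loc}$. In particular the support of $\one_T$ escapes to infinity. By \eqref{eta}, $\partial_t(v/\ell)$ is bounded in $L^2_{\rm loc}H^{-1}_{\rm loc}$. The Aubin-Lions lemma and the bound on $n$ give
\begin{equation}\label{strong}
v/\ell\to\xi\quad\text{in }L^2(\jt^{-4}dt;X_{-\alpha}),\qquad\|\jr^{-3}\xi(t)\|\lesssim\jt^{1/2}.
\end{equation}
The limit vanishes at $r=0$ and satisfies the orthogonality conditions. It solves the linearized equation, because $\|\cM+\cR\|/\ell\lesssim\ell\jt$.

Next, $(\eta,\eta^*)/\ell\to e^{i\omega t}(\xi,\bar\xi)$, while \eqref{good} gives
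\begin{equation}\label{highsmall}
\ell^{-2}\int\jt^{-2}y_l\,dt\lesssim_l\ell^2\to0
\end{equation}
for each $l$. So $\xi$ and $\bar\xi$ have spectrum in $(-\infty,\omega]$.

Finally, $\jt^{-1}\cN/\ell^2$ is bounded in $L^\infty_tX_{8\alpha}$, and the cubic term $\one_{r<1}\Phi_2v$ has norm $O(\e n)$. By \eqref{strong} and \eqref{Nbound}, in the corresponding weak-$*$ sense,
\[
\cN/\ell^2\rightharpoonup\cN_0+c_1(t)q+ic_2(t)\partial_Nq,
\]
with real $c_1,c_2=O(\jt)$. By Lemma \ref{geneig}(ii), the last two terms do not contribute to the left-hand side of \eqref{norad}. By \eqref{good}, $\cT/\ell^2\to0$ in $L^2(\jt^{-2}dt)$. Therefore \eqref{norad} holds, and Lemma \ref{rigid} gives $\xi=0$.

\emph{Step 3: contradiction.} Now $\eta/\ell$ and $(D-H)\eta/\ell$ tend to $0$ in $L^2(\jt^{-4}dt;X_{-\alpha})$. Let $\varpi(t)$ be a Schwartz function with spectrum in $[-1,1]$ and no zero in $[0,1]$, and set
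\[
g=\varpi(t)(1-\chi_0(D))\eta/\ell .
\]
Then $g$ and $(D-H)g$ tend to $0$ in $L^2_tX_{-\alpha}$, and $g$ has spectrum in $(-\infty,2]$. We take the Fourier transform in time and pair $(D-H)g$ with $e^{-2\alpha r}g$. This gives
\[
\int\langle He^{-\alpha r}g,e^{-\alpha r}g\rangle\,dt\le(2+\alpha^2)\|g\|^2_{L^2_tX_{-\alpha}}+o(1)=o(1).
\]
Since $H\ge-\frac12\partial_r^2-2$, we get $g\to0$ in $L^2_tX^1_{-\alpha}$. Together with \eqref{highsmall} for $l=0$, this shows that $\ell^{-2}\int_0^1G_0\to0$. But this quantity equals $1$. \qed

\section{Convergence of the mass of the ground state}\label{secconv}
We return to the untruncated solution. By Proposition \ref{mainprop} and Fatou's lemma as $T\to\infty$, the estimates of Sections \ref{secdec} and \ref{secsing} hold for it with $F\lesssim1$, $\one_T=0$ and $\cR=0$. In particular, as $t\to\infty$,
\begin{equation}\label{tozero}
n(t)\to0,\qquad\int_t^{t+1}G_R\to0\ \text{ for each }R,\qquad\eta(t)\rightharpoonup0\ \text{ in }H^1_0 .
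\end{equation}
The bound $|\dot a|\lesssim n$ only gives $\dot a\in L^2$. To prove convergence we use the energy instead.

\begin{prop}\label{energy}
The quantity $\langle H\eta(t),\eta(t)\rangle$ has a limit as $t\to+\infty$.
\end{prop}

We first explain how the theorem follows.

\subsection*{Proof of Theorem \ref{main}}
The properties of $\mathcal Z$ are in Proposition \ref{generic}. The bounds \eqref{mainbounds} follow from the construction of $a$ and $\theta$, \eqref{obs2} and Proposition \ref{mainprop}. By \eqref{tozero} we have $\int|\eta|^2/r\to0$, and so
\[
\cE(f)=\cE(q_{a(t)})+\langle H\eta(t),\eta(t)\rangle+o(1).
\]
The left-hand side is constant and $\partial_a\cE(q_a)=-\omega_a<0$. Hence $a(t)$ converges, by Proposition \ref{energy}. This gives weak convergence in \eqref{mainconv}. Strong convergence follows from the compactness of the embeddings of $H^1_{\rm rad}(\R^3)$ in $L^2_{\rm loc}$ and in $L^p$, $2<p<6$. \qed

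\subsection*{Proof of Proposition \ref{energy}}
For $\Lambda\in2^{\mathbb Z}$ let $\chi_\Lambda(E)=\chi(E/\Lambda)$, where now $\chi\in C_c^\infty(\frac12,2)$ is real and $\sum_\Lambda\chi_\Lambda^2=1$ on $(0,\infty)$. Fix a dyadic $c\le1$. In Steps 1 and 2 we take $\Lambda\ge c$ and let constants depend on $c$. Put
\[
\zeta_\Lambda=\chi_\Lambda(D)\eta,\qquad\zeta^*_\Lambda=\chi_\Lambda(D)\eta^*,\qquad\mathcal H_\Lambda(t)=\langle(H+U)\zeta_\Lambda,\zeta_\Lambda\rangle .
\]

\emph{Step 1: $\sum_\Lambda\|\dot{\mathcal H}_\Lambda\|_{L^1}<\infty$.} We have $D\zeta_\Lambda=(H+U)\zeta_\Lambda+\cG_1+\cG_2$, where
\[
\cG_1=[\chi_\Lambda(D),U]\eta+[\chi_\Lambda(D),K_a](\eta+\eta^*),\qquad\cG_2=K_a(\zeta_\Lambda+\zeta_\Lambda^*)+\chi_\Lambda(D)\cM .
\]
Therefore
\[
|\dot{\mathcal H}_\Lambda|\le|\langle\partial_tU\zeta_\Lambda,\zeta_\Lambda\rangle|+2|\langle\cG_1,D\zeta_\Lambda-\cG_1-\cG_2\rangle|+2|\langle\cG_2,(H+U)\zeta_\Lambda\rangle| .
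\]
By Proposition \ref{smooth}, the norms $\|\zeta_\Lambda\|_{L^\infty_rL^2_t}$ and $\|\zeta^*_\Lambda\|_{L^2_tX_{-\alpha}}$ are $O(\Lambda^{-1/2})$. The same proposition, for a cutoff equal to $1$ on $[c/2,\infty)$, shows that $\|\zeta_\Lambda\|_{L^2_tX^1_{-\alpha}}$ is square summable in $\Lambda$. Since $|\chi_\Lambda|_*\lesssim\Lambda^{-1}$, Lemma \ref{comm} gives $\cG_1=O(\Lambda^{-1})$ in $L^1_rL^2_t\cap L^2_{t,r}$.

For $r\le1$ we have $|\Phi_2|+r|\Phi_2'|\lesssim(nG_1)^{1/2}$ and $r^{1/2}|\Phi_1'|\lesssim n^{1/2}$. It follows that $\|\cM\|_{X^1_\alpha}\lesssim(nG_1)^{1/2}$, which is in $L^2_t$ by Lemma \ref{obs}. So $\|\cG_2\|_{L^2_tX^1_\alpha}$ is square summable in $\Lambda$.

Using $|\partial_tU|\lesssim\jr^{-2}$, we conclude that
\[
\|\dot{\mathcal H}_\Lambda\|_{L^1}\lesssim\Lambda^{-1/2}+\|\cG_2\|_{L^2_tX^1_\alpha}\|\zeta_\Lambda\|_{L^2_tX^1_{-\alpha}},
\]
which is summable.

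\emph{Step 2: comparison with the linear flow.} Let $\rho_t(s)=\eta(t+s)-e^{-isH}\eta(t)$, which is bounded in $H^1_0$. For every $R\geq1$,
\[
\|U\eta+S\|_{H^1}\le C_RG_R^{1/2}+CR^{-1}.
\]
By Duhamel's formula and \eqref{tozero}, $\|\rho_t(s)\|_{H^1}\to0$ as $t\to\infty$ for each $s$. We use Plancherel's theorem for $|s|\le2$ and the decay of $\check\chi_\Lambda$ for $|s|\ge2$, and get
\[
\sum_\Lambda\int_0^1\|\chi_\Lambda(D)\rho_t\|_{H^1}^2\,ds\lesssim\int\langle s\rangle^{-2}\|\rho_t(s)\|_{H^1}^2\,ds\to0 .
\]
Now $\chi_\Lambda(D)e^{-isH}=\chi_\Lambda(H)e^{-isH}$. The contribution of $U$ to $\mathcal H_\Lambda$, evaluated on $\chi_\Lambda(H)e^{-isH}\eta(t)$, is $O(\Lambda^{-1})$. For each $\Lambda$ it tends to zero, by \eqref{tozero}. Hence
\[
\int_t^{t+1}\sum_{\Lambda\ge c}\mathcal H_\Lambda=\Big\langle H\sum_{\Lambda\ge c}\chi_\Lambda^2(H)\eta(t),\eta(t)\Big\rangle+o(1).
\]

\emph{Step 3: conclusion.} By Step 1, the left-hand side has a limit as $t\to\infty$. The negative part of $H$ is compact, so the right-hand side differs from $\langle H\eta,\eta\rangle$ by at most $c\|\eta\|^2+o(1)$. Since $c$ is arbitrary, the proposition follows. \qed

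\appendix
\section{The Fermi golden rule for the hydrogen atom}\label{app}
Let $g_E$ solve $g''+(2/r+E)g=0$ with $g(0)=0$ and $g'(0)=1$. At $N=0$ we have $\Psi_\lambda=(g_{\lambda-1},0)$ and $\varphi=2g_{-1}$. So the next lemma says that $N=0$ is generic.

\begin{lem}\label{hydrogen}
For $E=-j^{-2}$ with $2\le j\le\infty$,
\[
\Gamma_E:=\int_0^\infty\Phi[g_{-1}g_E]\,g_E\,g_{1+2E}\,dr>0 .
\]
\end{lem}

\begin{proof}
Write $g=g_E$, $\tilde g=g_{1+2E}$ and $d=1+E\ge3/4$. Note that $1+2E\in[\frac12,1]$. Integration by parts gives $\Gamma_E=\int_0^\infty P\widetilde P\,r^{-2}dr$, where
\[
P=\int_0^rg_{-1}g=\frac{g_{-1}'g-g_{-1}g'}d,\qquad\widetilde P=\int_0^rg\tilde g=\frac{g'\tilde g-g\tilde g'}d .
\]
We compare with four fixed solutions. Three of them are
\[
g_{-1}=re^{-r},\qquad g_{-1/4}=r(1-r/2)e^{-r/2},\qquad g_0=\sqrt{r/2}\,J_1(\sqrt{8r}),
\]
and the fourth is $g_1$. The first two positive zeros of $g_0$ are $1.83\ldots$ and $6.15\ldots$. We have $g_E=\sum c_ir^i$, with $c_0=0$, $c_1=1$ and $i(i+1)c_{i+1}=-2c_i-Ec_{i-1}$. Summing $25$ terms gives the following values, with errors less than $10^{-4}$:
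\[
\begin{array}{c|rrrr}
r&g_0&g_0'&g_1&g_1'\\\hline
1&0.2830&-0.1965&0.2078&-0.3502\\
7/5&0.1685&-0.3541&0.0330&-0.4875\\
5&-0.3190&0.2288&0.3625&0.0708
\end{array}
\]
On $(0,\frac75]$ we have $1+2/r\le3.4/r$. By Sturm comparison with $g_0(1.7r)$, the function $g_1$ has at most one zero there, and hence none by the table. Beyond $\frac75$ its zeros are more than $2$ apart. So it has at most two zeros in $(0,5]$. Moreover, on $(0,\frac75]$ the function $g_{E'}$ is positive and decreasing in $E'\le1$.

\emph{Step 1: $P,\widetilde P>0$ on $(0,5]$.} Let $\vartheta_{E}$ be the Pr\"ufer angle, defined by $\cot\vartheta_E=g_E'/g_E$ and $\vartheta_E(0)=0$. It increases with $E$. The sign of $P$ is that of $\sin(\vartheta_E-\vartheta_{-1})$, and the sign of $\widetilde P$ is that of $\sin(\vartheta_{1+2E}-\vartheta_E)$. So it suffices to show that
\[
\vartheta_0-\vartheta_{-1}<\pi,\qquad\vartheta_1-\vartheta_{-1/4}<\pi\qquad\text{on }(0,5].
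\]
Once such a difference reaches $\pi$ it stays at least $\pi$, so we only need to check $r=5$. There
\[
\vartheta_{-1}\in(0,\pi),\qquad\vartheta_{-1/4},\vartheta_0\in(\pi,2\pi),\qquad\vartheta_1\in(2\pi,3\pi).
\]
The table gives $\cot\vartheta_0>-0.72>-\frac45=\cot\vartheta_{-1}$ and $\cot\vartheta_1>0.19>\frac1{30}=\cot\vartheta_{-1/4}$, as required.

\emph{Step 2: the main contribution.} By monotonicity in the energy,
\begin{gather*}
P(1)\ge\int_0^1g_{-1}g_0=-g_0'(1)/e>0.072,\\
\widetilde P(1)\ge\int_0^1g_0g_1=(g_0'g_1-g_0g_1')(1)>0.058 .
\end{gather*}
On $(0,1]$ the functions $g_{-1},g,\tilde g$ are positive and concave, so $P/r^3$ and $\widetilde P/r^3$ decrease. On $[1,\frac75]$ both $P$ and $\widetilde P$ increase. With Step 1,
\begin{equation}\label{appmain}
\int_0^5P\widetilde P\,\frac{dr}{r^2}\ge P(1)\widetilde P(1)\Big(\frac15+\frac27\Big)>0.002 .
\end{equation}

\emph{Step 3: the tail.} The function
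\[
\Theta_E=g_E'^2+(2/r+E)g_E^2=1-2\int_0^rg_E^2\,s^{-2}ds
\]
decreases in $r$. At $r=\frac75$ it increases with $E\le1$. By the table, for $r\ge\frac75$,
\[
\Theta_E\le\Theta_0(7/5)<\tau^2:=0.17,\qquad\tilde g'^2+\tilde g^2/2\le\Theta_{1+2E}\le\Theta_1(7/5)<1/4 .
\]
Thus $|g'|\le\tau$ on $[\frac75,2j^2]$. For finite $j$ and $r\ge2j^2$, the function $|g|$ is convex and tends to zero, so $|g'|$ decreases. Hence $|g'|\le\tau$ on all of $[\frac75,\infty)$.

By Sturm comparison, the first zero $r_1$ of $g$ lies in $(\frac75,2]$, and $g$ has no other zero in $(0,6]$. We have $2/r+E\ge2/(r+2-r_1)-\frac14$ and $|g_{-1/4}'(2)|=1/e$. Another comparison therefore gives, on $[r_1,6]$,
\[
|g(r)|\le\tau e\,|g_{-1/4}(r+2-r_1)|\le\tau e\,|g_{-1/4}(3+\sqrt5)|<1.7\,\tau .
\]
Let $r\ge5$ and $s=\max(r-6,0)$. Then
\[
\Sigma:=g^2+2g'^2\le\tau^2\big((1.7+s)^2+2\big)\le\tau^2r(1+s).
\]
By Cauchy-Schwarz, $d|P|\le re^{-r}(3\Sigma/2)^{1/2}$ and $d|\widetilde P|\le\Sigma^{1/2}/2$. Consequently
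\[
\int_5^\infty|P\widetilde P|\frac{dr}{r^2}\le\frac{16}9\cdot\frac{\sqrt{3/2}}2\cdot0.17\,\big(e^{-5}+e^{-6}\big)<0.0018 .
\]
Together with \eqref{appmain}, this proves the lemma.
\end{proof}

\end{document}
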